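\documentclass[journal]{IEEEtran}

\usepackage{amsmath,amssymb,amsthm,algorithm,float}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\aaa}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\rr}{\mathbf{r}}
\newcommand{\mm}{\boldsymbol{\mu}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Reconstruction of nonnegative images from their Fourier magnitudes, at a noise level that does not depend on the image size}
\author{Claude}
\date{Autonomous unpublished manuscript}
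\maketitle

\begin{abstract}
We study the recovery of a nonnegative image, in dimension two or higher, from the magnitudes of its oversampled Fourier transform. No masks or reference signals are used. The classic theory shows that these measurements determine a generic image. It does not say how much noise can be tolerated as the number of pixels grows, and the problem is widely regarded as ill-conditioned.

We show that, for a broad class of random images, the tolerable noise does not decrease with the number of pixels. For every $\varepsilon>0$ there is a $\delta>0$, independent of the image size, such that the following holds with overwhelming probability: every nonnegative image that obeys a loose support constraint and fits the magnitudes to accuracy $\delta$ equals the true image to accuracy $\varepsilon$, up to a shift and a flip. The class includes arbitrarily small random perturbations of any bounded image. For identically distributed pixels, our conditions are necessary as well as sufficient. As a consequence, a constant number of photons per pixel is necessary and sufficient for reconstruction from a single diffraction pattern. The estimator is a nonconvex least-squares program, and we do not claim a polynomial running time.
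\end{abstract}

\section{Introduction}

\subsection{Problem Setup}

Fix a dimension $d\ge2$ and constants $0<\alpha\le\beta<1/2$. An {\em image} is a real array $\x=(x[j])$ indexed by $j\in\Z_m^d$, and $M=m^d$ is its number of entries. We write
\begin{gather*}
\av{\x}=\frac1M\sum_j x[j],\qquad \|\x\|^2=\av{|\x|^2},\\
\hat x[k]=\frac1{\sqrt M}\sum_j x[j]\,e^{-2\pi i\,j\cdot k/m},
\end{gather*}
so that $\|\hat\x\|=\|\x\|$. The positive and negative parts of a number $t$ are $t^{\pm}=\max(\pm t,0)$, and such operations act entrywise on arrays.

The unknown image $\x$ is nonnegative and vanishes outside a cube $\Lambda$ of side $n$, where $\alpha m\le n\le\beta m$. Its transform is therefore oversampled by a factor greater than two along each axis, and measuring $|\hat\x|$ amounts to measuring its autocorrelation. An image $\y$ is called {\em admissible} if it is nonnegative and vanishes outside some cube of side at most $\beta m$. This cube may be larger than $\Lambda$, so the support need not be known tightly. The {\em residual} of $\y$ is
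\begin{equation}
\res(\x,\y)=\big\|\,|\hat\x|-|\hat\y|\,\big\|.
\end{equation}
We ask whether a small residual forces an admissible $\y$ to be close to $\x$, where the meaning of ``small'' may not depend on $m$.

\subsection{Trivial Ambiguities}

The magnitudes are unchanged by the $2M$ maps $x[j]\mapsto x[\pm j+l]$, $l\in\Z_m^d$. We denote this group of shifts and flips by $\mathcal G$, and measure errors by
\begin{equation}
\dist(\x,\y)=\min_{g\in\mathcal G}\|\y-g\x\|.
\end{equation}

Noise can create one more ambiguity. If $\x$ is random with mean $\mm=\E\x$, its {\em contrast reversal} is
\begin{equation}
\x^\circ=2\mm-\x .
\end{equation}
For identically distributed pixels, $\x$ and $\x^\circ$ have nearly the same Fourier magnitudes. This is Babinet's principle. It matters only when $\x^\circ$ is essentially nonnegative.

\subsection{Classic Results}

The classic uniqueness theorem is algebraic. A generic polynomial in two or more variables is irreducible, so a generic image is determined by its autocorrelation \cite{bruck,hayes}. Uniqueness persists under small perturbations \cite{sanz}, and the factorization can be carried out by following the sheets of the zero set \cite{lane}. These results do not control the dependence on the image size; see \cite{bendory} for a survey.

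In practice, one searches for an image that fits the data and satisfies support and sign constraints, following Fienup \cite{fienup}. The closest earlier work on the conditioning of this problem is that of Barnett, Epstein, Greengard and Magland \cite{barnett}. They show that, with a support constraint, it is in general not well posed, and they analyze the local geometry of the nonnegativity constraint. In infinite dimensions, phase retrieval from a frame is never uniformly stable \cite{cahill}.

Most positive results change the experiment. Jaganathan and Hassibi \cite{jh}, whose paper is our starting point, point to the lack of guarantees for the unmasked problem. They introduce three masks, prove that a semidefinite program then recovers almost all signals from exact data, and study noise by simulation. Random masks lead to strong guarantees, at the price of several exposures \cite{candes,huangli,cai}. Without masks, stability has recently been studied for sparse periodic signals \cite{zhang} and for unions of two intervals \cite{xia}.

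\subsection{Contributions}

We prove that support and nonnegativity alone make the unmasked problem stable, uniformly in the image size, for images with independent pixels under mild conditions (Theorem \ref{thm:main}). The noise may be chosen adversarially after the image is drawn. To our knowledge, no size-independent guarantee was previously available for this problem. We deduce that the number of photons needed is proportional to the number of pixels (Theorem \ref{thm:photon}). For identically distributed pixels, we show that the conditions are sharp (Theorem \ref{thm:sharp}).

Two limitations should be stated. The noise threshold is obtained by compactness and is not explicit. Also, our theorem certifies any admissible image that fits the data, but it does not provide an efficient way to find one.

Section \ref{sec:motivation} describes the two applications behind the result and its proof. Section \ref{sec:main} contains the estimator and its guarantees, Section \ref{sec:sharp} the counterexamples, and Section \ref{sec:conclusions} our conclusions. The two tools used in the proofs are developed in Sections \ref{sec:zeros} and \ref{sec:conc}.

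\section{Motivation}
\label{sec:motivation}

\subsection{Diffraction Imaging}

In coherent diffraction imaging, the detector records independent photon counts
\begin{equation}
\label{eq:poisson}
N[k]\sim\mathrm{Poisson}\big(\lambda\,|\hat x[k]|^2\big),\qquad k\in\Z_m^d .
\end{equation}
The expected total is $\lambda M\|\x\|^2$, so $\lambda$ is the dose per pixel up to a constant factor. Radiation damage limits $\lambda$, and may allow only one exposure. A guarantee that tolerates relative noise $n^{-c}$ requires a dose per pixel of order $n^{2c}$, which is unbounded for large objects.

On the basis of a mutual information criterion and numerical experiments, Elser and Eisebitt \cite{elser} proposed that the reconstruction of binary contrast becomes unique above a fixed number of photons per pixel. Theorem \ref{thm:photon} establishes this scaling for approximate recovery in our model.

\subsection{Blind Equalization}

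Second-order statistics cannot detect an all-pass filter. Blind equalization removes this ambiguity through the distribution of the input: a unit-energy filter that preserves the law of a non-Gaussian i.i.d.\ input must be a signed delay \cite{bgr,donoho}. For bounded inputs there is a simple version of this principle, because the peak output is governed by the $\ell_1$-norm of the filter \cite{vembu}.

We borrow this idea. Any image with the right magnitudes is an all-pass filtered copy of $\x$, and we would like nonnegativity to force the filter to be a delay. The difficulty is that the filter is chosen after $\x$ is seen, and has more free phases than $\x$ has pixels. The main part of our proof shows that, when $d\ge2$, oversampling leaves only $o(M)$ of these parameters free.

\section{Reconstruction from support and nonnegativity}
\label{sec:main}

We assume that the pixels $x[j]$, $j\in\Lambda$, are independent, with means $\mu[j]$. They need not be identically distributed. Fix constants $B,\gamma>0$ and a function $\psi:(0,\infty)\to(0,1]$. The following conditions are imposed on every $j\in\Lambda$:
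\begin{itemize}
\item[(A1)] $0\le x[j]\le B$ and $\mu[j]\ge\gamma$.
\item[(A2)] For every $t>0$, each of the events $x[j]\le t$ and $x[j]\ge2\mu[j]-t$ has probability at least $\psi(t)$.
\end{itemize}
In words, a pixel can be nearly dark, and it can be nearly twice as bright as its mean. To exclude contrast reversal, we use a third condition:
\begin{itemize}
\item[(A3)] $\PP\big(x[j]\ge2\mu[j]+\gamma\big)\ge\gamma$.
\end{itemize}
The estimator is the usual one.

\begin{algorithm}[H]
\caption{Nonnegative least-squares reconstruction}
{\bf Inputs}: Noisy magnitudes $\aaa$, and a cube $\Lambda'\supseteq\Lambda$ of side at most $\beta m$.\\
{\bf Output}: An image estimate $\y$.
\begin{itemize}
\item Return a solution of
\begin{align*}
&\textrm{minimize}\qquad \big\|\,|\hat\y|-\aaa\,\big\|,\\
&\textrm{subject to}\qquad \y\ge0,\quad \y=0\ \textrm{outside}\ \Lambda'.
\end{align*}
\end{itemize}
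\label{algo}
\end{algorithm}

If $\|\aaa-|\hat\x|\|\le\delta/2$, the output is admissible and has residual at most $\delta$. The same is true of any feasible point with objective value at most $\delta/2$, however it was found. The following theorem therefore applies to all such points.

\begin{thm}
\label{thm:main}
Suppose (A1) and (A2) hold, and let $\varepsilon>0$. There are $\delta,c>0$ and $m_0$, depending only on $\varepsilon,d,\alpha,\beta,B,\gamma,\psi$, such that for $m\ge m_0$ the following holds with probability at least $1-e^{-cM}$. Every admissible $\y$ with $\res(\x,\y)\le\delta$ satisfies
\begin{equation}
\label{eq:Delta}
\Delta(\x,\y):=\min\{\dist(\x,\y),\dist(\x^\circ,\y)\}\le\varepsilon .
\end{equation}
If (A3) also holds, the conclusion is $\dist(\x,\y)\le\varepsilon$.
\end{thm}

\begin{proof}
We use a fact about the zeros of Gaussian entire functions (Section \ref{sec:zeros}) and a concentration inequality (Section \ref{sec:conc}). Put $\tilde\x=\x-\mm$. By (A1) and (A2), the variance $v[j]$ of each pixel in $\Lambda$ lies between $v_0=\psi(\gamma/2)\gamma^2/4$ and $B^2$. The letter $C$ denotes constants that depend only on the fixed parameters.

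Take any sequence of pixel laws satisfying (A1) and (A2), with $m\to\infty$, and any sequence $\delta_m\to0$ with $\delta_m\le1$. Call a real image $\y$ {\em consistent} if it vanishes outside a cube of side at most $\beta m$ and $\res(\x,\y)\le\delta_m$. The image $\x$ is itself consistent, and every consistent $\y$ has $\|\y\|\le B+1$. Steps 1 to 4 prove that
\begin{equation}
\label{eq:limit}
\sup_{\y\ge0\ \mathrm{consistent}}\Delta(\x,\y)\to0\quad\textrm{in probability}.
\end{equation}
Step 5 deduces the theorem.

\medskip
{\em Step 1: On most short frequency segments, the phase error is linear, up to conjugation.}
Fix an integer $R$, and let $e_1,e_2$ be the first two coordinate vectors. Define $D_R[k]\ge0$ by
\begin{equation*}
D_R[k]^2=\min\ \frac1R\sum_{s=0}^{R-1}\big|\hat y[k+se_2]-e^{i(\theta+\tau s)}\xi_s\big|^2 .
\end{equation*}
The minimum is over $\theta,\tau\in[0,2\pi]$ and over two choices of the sequence $(\xi_s)$, namely $(\hat x[k+se_2])_s$ and its complex conjugate. We claim that
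\begin{equation}
\label{eq:local}
\sup_{\y\ \mathrm{consistent}}\av{\min(D_R,1)}\to0\quad\textrm{in probability}.
\end{equation}

The supremum is over a compact set, and we choose a maximizer $\y$ as a measurable function of $\x$. Let $k$ be uniform on $\Z_m^d$ and independent of $\x$. It suffices to show that every subsequence has a further subsequence along which $\E\min(D_R[k],1)\to0$.

Shifting $\x$ or $\y$ does not change $D_R$. In this step we may therefore assume that $\Lambda\subseteq[-n/2,n/2]^d$ and that $\y$ is supported in $[-\beta m/2,\beta m/2]^d$. Put $u_j=(2\pi/m)(j_1,j_2)$. For an image $\w$ and $z\in\C^2$, define
\begin{equation*}
F_\w(z)=\frac1{\sqrt M}\sum_j w[j]\,e^{-2\pi i\,j\cdot k/m}\,e^{-i\,u_j\cdot z}.
\end{equation*}
For $z\in\Z^2$ this equals $\hat w[k+z_1e_1+z_2e_2]$. Averaging over $k$ gives
\begin{equation}
\label{eq:parseval}
\E_k|F_\w(z)|^2=\frac1M\sum_j w[j]^2e^{2u_j\cdot\im z}.
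\end{equation}
By the sub-mean value inequality and Montel's theorem, the triples $(F_{\mm},F_{\tilde\x},F_\y)$ are tight for locally uniform convergence. We pass to a subsequence along which:
\begin{itemize}
\item[(a)] the triples converge in law to $(F_0,\Gamma,G)$;
\item[(b)] $\pi n/m\to\Omega>0$;
\item[(c)] the measures that put mass $v[j]/M$ at $u_j$, for $j\in\Lambda$, converge weakly.
\end{itemize}
Since $v_0\le v[j]\le B^2$, the limit in (c) has a density $\varphi$ on $[-\Omega,\Omega]^2$ that lies between two positive constants.

We now identify $\Gamma$. Given $k$, the function $F_{\tilde\x}$ is a sum of independent centered terms, each $O(M^{-1/2})$ on compact sets. Its covariance does not depend on $k$, and converges to $\int\varphi(u)e^{-iu\cdot(z-\bar z')}du$. Its pseudo-covariance is
\begin{equation*}
\frac1M\sum_{j\in\Lambda}v[j]\,e^{-iu_j\cdot(z+z')}e^{-2\pi i\,(2j)\cdot k/m}.
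\end{equation*}
The points $2j$, $j\in\Lambda$, are distinct modulo $m$, so this has mean square $O(1/M)$ over $k$. By Lindeberg's theorem, the conditional finite-dimensional laws of $F_{\tilde\x}$ given $k$ converge in probability to those of a circular Gaussian field with the above covariance. The function $F_{\mm}$ depends only on $k$. Hence $\Gamma$ is that Gaussian field and is independent of $F_0$. By (\ref{eq:parseval}) and Fatou's lemma,
\begin{equation*}
\E|F_0(z)|^2\le C\int_{[-\Omega,\Omega]^2}e^{2u\cdot\im z}du .
\end{equation*}
Thus $F=F_0+\Gamma$ satisfies the hypotheses of Lemma \ref{lem:zeros}.

Next, we compare $F$ with $G$. By (\ref{eq:parseval}), both have second moments at most $Ce^{2\pi\beta(|z_1|+|z_2|)}$. Fix $\beta'\in(\beta,1/2)$. Almost surely, $(|F|^2+|G|^2)e^{-2\pi\beta'(|z_1|+|z_2|)}$ is integrable over $\C^2$. By the sub-mean value inequality, $F$ and $G$ are then $O(e^{\pi\beta'(|z_1|+|z_2|)})$. Also, for $z\in\Z^2$,
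\begin{equation*}
\E\big(|F_\x(z)|-|F_\y(z)|\big)^2\le\delta_m^2,
\end{equation*}
so $|F|=|G|$ on $\Z^2$ almost surely.

Write $F^\star(z)=\overline{F(\bar z)}$. The entire function $GG^\star-FF^\star$ vanishes on $\Z^2$ and has exponential type at most $2\pi\beta'<\pi$ in each variable. Carlson's theorem states that a one-variable entire function of type less than $\pi$ which vanishes on $\Z$ is zero \cite{boas}. Applying it to each variable in turn gives $GG^\star=FF^\star$.

By Lemma \ref{lem:line}, there are real $\theta,\tau$ such that $G(0,s)$ equals $e^{i(\theta+\tau s)}F(0,s)$ for all real $s$, or equals $e^{i(\theta+\tau s)}\overline{F(0,s)}$ for all real $s$. Now $\min(D_R[k],1)$ is a bounded continuous function of $(F_\x,F_\y)$, and this function vanishes at $(F,G)$ almost surely. This proves (\ref{eq:local}).

\medskip
{\em Step 2: Every consistent image is close to one of few affine functions of $\x$.}
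Fix $\eta\in(0,1/2)$ and let $R=\lceil1/\eta\rceil$. On each line parallel to $e_2$, cut the frequencies with $0<k_2<m/2$ into segments of $R$ consecutive points, leaving fewer than $R$ unused. There are at most $\eta M$ segments. Together with their negatives, they cover all but $O(RM/m)$ frequencies, and they do not cover $k=0$.

A {\em patchwork} is a linear map $\T$ on real images that acts on the Fourier transform as follows. On each segment, it either conjugates the coefficients or not, and then multiplies them by $e^{i(\theta+\tau s)}$. These choices may vary from segment to segment. On the negatives of the segments, its action is fixed by Hermitian symmetry. It leaves the other frequencies unchanged.

A patchwork is orthogonal and preserves the mean. Conjugating $\hat\x$ corresponds to flipping $\x$, so its matrix has the form
\begin{equation}
\label{eq:kernel}
T_{lj}=p[l-j]+q[l+j],\qquad\sum_l\big(p[l]^2+q[l]^2\big)=1,
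\end{equation}
with real kernels $p$ and $q$.

For a consistent $\y$, let $\mathcal E$ consist of the uncovered frequencies, the segments whose first point has $D_R>\eta$, and their negatives. By (\ref{eq:local}), with probability tending to one, $|\mathcal E|\le\eta M$ for every consistent $\y$. On the other segments, use the minimizing choices in $D_R$ to define a patchwork $\T$. Then
\begin{equation*}
\|\y-\T\x-\rr\|\le\eta ,
\end{equation*}
where $\rr$ is the projection of $\y-\T\x$ onto the frequencies in $\mathcal E$. In particular, $\|\rr\|\le2B+1$.

We now discretize. Round each $\theta$ to a multiple of $\eta$ and each $\tau$ to a multiple of $\eta/R$. This changes $\T$ by at most $2\eta$ in operator norm. Each segment now has $O(\eta^{-3})$ options, including whether it belongs to $\mathcal E$. Given $\mathcal E$, the image $\rr$ lies in a ball of radius $2B+1$ in a real space of dimension at most $\eta M$. This ball has an $\eta$-net with at most $(C/\eta)^{\eta M}$ points, and we round $\rr$ to the net.

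Put $\bb=\T\mm+\rr$. The pairs $(\T,\bb)$ obtained in this way belong to a deterministic family of size at most $\exp(C\eta\log(1/\eta)M)$, and $\|\y-\T\tilde\x-\bb\|\le C\eta$.

Finally, let $\eta\to0$ sufficiently slowly. We obtain deterministic families $\mathcal P_m$ of pairs $(\T,\bb)$, with $\T$ a patchwork, $\|\bb\|\le C$ and $\log|\mathcal P_m|=o(M)$. With probability tending to one, every consistent $\y$ can be written as
\begin{equation}
\label{eq:rep}
\y=\T\tilde\x+\bb+\h,\qquad(\T,\bb)\in\mathcal P_m,\quad\|\h\|=o(1),
\end{equation}
where the $o(1)$ is uniform in $\y$.

\medskip
{\em Step 3: A patchwork that preserves nonnegativity is nearly a signed shift or flip.}
Let $(\T,\bb)\in\mathcal P_m$ be any deterministic sequence such that
\begin{equation}
\label{eq:hyp}
\E\av{(\T\tilde\x+\bb)^-}\to0,\qquad\av{\bb}-\av{\mm}\to0 .
\end{equation}
We claim that there are $g\in\mathcal G$ and signs $\varsigma=\pm1$, depending on $m$, such that
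\begin{equation}
\label{eq:rigid}
\E\|(\T-\varsigma g)\tilde\x\|\to0,\qquad\av{|\bb-g\mm|}\to0 .
\end{equation}

Fix $\rho\in(0,1)$, and call an entry of $\T$ {\em large} if its modulus exceeds $\rho$. Each row has at most $\rho^{-2}$ large entries, and their moduli sum to at most $1/\rho$. Write $(\T\tilde\x)[l]=W'_l+W''_l$, where $W'_l$ collects the terms with large entries. The two parts are independent and centered. Define
\begin{equation*}
L[l]=\sum_{j:\,|T_{lj}|>\rho}|T_{lj}|\,\mu[j],\qquad V[l]=\operatorname{Var}W''_l\le B^2 .
\end{equation*}

First consider the large entries. Fix $t>0$. Suppose that $x[j]\le\rho t$ for each positive large entry of row $l$, and $x[j]\ge2\mu[j]-\rho t$ for each negative one. Then $W'_l\le-L[l]+t$. By (A2),
\begin{equation}
\label{eq:large}
\PP\big(W'_l\le-L[l]+t\big)\ge\psi(\rho t)^{1/\rho^2}.
\end{equation}
Cantelli's inequality gives $\PP(W''_l\le t)\ge t^2/(t^2+B^2)$. Hence
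\begin{equation*}
\E\big(W'_l+W''_l+b[l]\big)^-\ge c(\rho,t)\,\big(L[l]-b[l]-2t\big)^+
\end{equation*}
for some $c(\rho,t)>0$ independent of $l$ and $m$. Average over $l$, apply (\ref{eq:hyp}), and let $t\to0$. For each fixed $\rho$, we get
\begin{equation}
\label{eq:Lb}
\av{(L-\bb)^+}\to0 .
\end{equation}

Next, we show that the small entries carry little energy. Fix $A>1$, and consider a row with $V[l]\ge A^{-2}$ and $b[l]\le A$. Each summand of $W''_l$ is bounded by $B\rho$. By the Berry--Esseen theorem,
\begin{equation*}
\PP(W''_l\le-A-2)\ge\PP\big(\mathcal N(0,1)\le-A(A+2)\big)-CA\rho .
\end{equation*}
The right side is positive once $\rho$ is small in terms of $A$. Combining this with (\ref{eq:large}) for $t=1$, we see that $\E(W'_l+W''_l+b[l])^-$ is bounded below by a positive constant depending on $A$ and $\rho$. By (\ref{eq:hyp}), there are only $o(M)$ such rows. Since $\|\bb\|\le C$, at most $CM/A^2$ rows have $b[l]>A$. Thus $\limsup_m\av{V}\le C/A^2$ for all sufficiently small $\rho$.

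For $j\in\Lambda$, let $\sigma_j$ be the sum of the squares of the entries of column $j$ that are not large. We have $M\av{V}=\sum_jv[j]\sigma_j\ge v_0\sum_j\sigma_j$. As $A$ was arbitrary,
\begin{equation}
\label{eq:small}
\lim_{\rho\to0}\ \limsup_{m\to\infty}\ \frac1M\sum_{j\in\Lambda}\sigma_j=0 .
\end{equation}

Now we compare $\ell_1$- and $\ell_2$-norms. Let $T^*_j=\max_l|T_{lj}|\le1$. The columns are unit vectors, and $1/T^*_j\ge2-T^*_j$, so
\begin{equation*}
\sum_{l:\,|T_{lj}|>\rho}|T_{lj}|\ge\frac{1-\sigma_j}{T^*_j}\ge1+(1-T^*_j)-2\sigma_j .
\end{equation*}
Multiply by $\mu[j]$ and sum over $j\in\Lambda$. By (\ref{eq:hyp}) and (\ref{eq:Lb}), $\av{L}\le\av{\mm}+o(1)$. Therefore
\begin{equation*}
\gamma\sum_{j\in\Lambda}(1-T^*_j)\le2B\sum_{j\in\Lambda}\sigma_j+o(M).
\end{equation*}
The left side does not depend on $\rho$, so it is $o(M)$ by (\ref{eq:small}).

Fix $t\in(0,1/2)$. All but $o(M)$ of the at least $\alpha^dM$ columns $j\in\Lambda$ contain an entry of modulus at least $1-t$. On the other hand, at most $t^{-4}$ of them have a row $l$ with both $|p[l-j]|>t$ and $|q[l+j]|>t$. Indeed, each kernel has at most $t^{-2}$ such entries, the pair $(l-j,l+j)$ determines $2j$, and $2j$ determines $j\in\Lambda$. Hence, for large $m$, one of $p$ and $q$ has an entry of modulus at least $1-2t$.

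As $t$ was arbitrary, the largest entry of $p$ and $q$ tends to one in modulus. Let $\varsigma$ be its sign, and let $g$ be the corresponding shift or flip. By (\ref{eq:kernel}), the Euclidean norms of the columns of $\T-\varsigma g$ tend to zero uniformly. Since the pixels are independent, this gives the first part of (\ref{eq:rigid}).

For the second part, take $\rho=1/2$. Then $L\ge(1-o(1))\,g\mm$, so $\av{(g\mm-\bb)^+}\to0$ by (\ref{eq:Lb}). Finally,
\begin{equation*}
\av{|\bb-g\mm|}=\av{\bb}-\av{\mm}+2\av{(g\mm-\bb)^+}\to0 .
\end{equation*}

\medskip
{\em Step 4: Proof of (\ref{eq:limit}).}
Consider the following functions of $\x$, for all $(\T,\bb)\in\mathcal P_m$, $g\in\mathcal G$ and $\varsigma=\pm1$:
\begin{equation}
\label{eq:functions}
\av{(\T\tilde\x+\bb)^-},\qquad\|(\T-\varsigma g)\tilde\x\|,\qquad\av{\mm\tilde\x}.
\end{equation}
Here $\mm\tilde\x$ is the entrywise product. There are $e^{o(M)}$ such functions, and each is $C$-Lipschitz. By Lemma \ref{lem:conc} and a union bound, with probability tending to one, all of them are within a common $o(1)$ of their expectations.

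For each $m$, fix any realization $\x$ for which this event and (\ref{eq:rep}) both hold. Fix also any nonnegative consistent $\y$, and its pair $(\T,\bb)$. It suffices to show that $\Delta(\x,\y)\to0$ for every such sequence of choices.

Since $\y\ge0$, we have $\av{(\T\tilde\x+\bb)^-}\le\|\h\|\to0$. The expectation of this function therefore tends to zero as well. Since $\x,\y\ge0$, the magnitudes at $k=0$ give $|\av{\y}-\av{\x}|\le\delta_m$. As $\T$ preserves the mean,
\begin{equation*}
\av{\bb}=\av{\y}-\av{\tilde\x}-\av{\h}=\av{\mm}+o(1).
\end{equation*}
So (\ref{eq:hyp}) holds, and Step 3 provides $g$ and $\varsigma$. By concentration, $\|(\T-\varsigma g)\tilde\x\|\to0$ for our realization.

Let $\x'=\mm+\varsigma\tilde\x$, which is $\x$ or $\x^\circ$. We have
\begin{equation*}
\y-g\x'=(\T-\varsigma g)\tilde\x+(\bb-g\mm)+\h,
\end{equation*}
so $\av{|\y-g\x'|}\to0$. Moreover, $|\|\y\|-\|\x\||\le\delta_m$ and $\|\x^\circ\|^2-\|\x\|^2=-4\av{\mm\tilde\x}\to0$. The entries of $\x'$ are bounded by $2B$, and hence
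\begin{equation*}
\|\y-g\x'\|^2\le\|\y\|^2-\|\x'\|^2+4B\av{|\y-g\x'|}\to0 .
\end{equation*}

\medskip
{\em Step 5: The probability bound.}
Keeping $\mm$ fixed, let $\mathcal A(\delta,\varepsilon)$ be the set of $\x\in[0,B]^\Lambda$ for which some admissible $\y$ has $\res(\x,\y)\le\delta$ and $\Delta(\x,\y)\ge\varepsilon$. There are $\delta\in(0,\varepsilon/2)$ and $m_0$ such that
\begin{equation*}
\PP\big(\mathcal A(2\delta,\varepsilon/2)\big)\le1/2
\end{equation*}
for all $m\ge m_0$ and all laws satisfying (A1) and (A2). Otherwise, we could select a sequence contradicting (\ref{eq:limit}).

Both $\res$ and $\Delta$ are $1$-Lipschitz in $\x$. So $\mathcal A(\delta,\varepsilon)$ is at distance at least $\delta$ from the complement of $\mathcal A(2\delta,\varepsilon/2)$. Lemma \ref{lem:conc} gives $\PP(\mathcal A(\delta,\varepsilon))\le2\exp(-\delta^4M/B^4)$, which proves (\ref{eq:Delta}).

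Under (A3), $\E\av{(\x^\circ)^-}\ge\gamma^2\alpha^d$. By Lemma \ref{lem:conc}, with probability at least $1-e^{-cM}$, every $\y\ge0$ has $\dist(\x^\circ,\y)\ge\gamma^2\alpha^d/2$. We may assume that $\varepsilon$ is smaller than this number, and the last assertion follows.
\end{proof}

{\bf Remarks}: (i) Steps 1 and 2 do not use the sign of $\y$, so they also describe the near-solutions under a support constraint alone. Each one is approximately a patchwork of upright and twin copies of $\x$, outside a small set of frequencies. A division of the Fourier plane into upright and twin regions has been observed in stagnating iterative algorithms \cite{twin}.

(ii) The assumption $d\ge2$ is used only in Step 1. In one dimension, the zeros of the transform can be reflected independently, and there is no analogue of Lemma \ref{lem:line}.

(iii) The zero frequency fixes the $\ell_1$-norm of a nonnegative image. This observation, used in Step 4, also plays a role in \cite{barnett}.

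\subsection{Extension to Arbitrary Images}

The means $\mu[j]$ may vary arbitrarily from pixel to pixel. Theorem \ref{thm:main} is therefore a smoothed-analysis statement, in the sense of \cite{spielman}, about every bounded image.

To see this, take any $\w\in[0,1]^\Lambda$ and any $0<\vartheta\le1/10$. Independently, replace each pixel by $0$ with probability $\vartheta$ and by $3$ with probability $\vartheta$. The means lie in $[3\vartheta,1+\vartheta]$, so (A1)--(A3) hold with $B=3$, $\gamma=\vartheta$ and $\psi\equiv\vartheta$. Thus, whatever $\w$ is, an arbitrarily sparse salt-and-pepper perturbation of it is stably determined, with a noise threshold independent of $\w$ and of its size.

The theorem also covers independent binary pixels whose occupation probabilities follow any profile in a fixed compact subinterval of $(0,1/2)$.

\subsection{Photon Noise}

\begin{thm}
\label{thm:photon}
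Suppose (A1)--(A3) hold, and the data are the counts (\ref{eq:poisson}).
\begin{itemize}
\item[(a)] For every $\varepsilon>0$ there is a $\lambda_1$, independent of $m$, with the following property. If $\lambda\ge\lambda_1$, then Algorithm \ref{algo} with input $a[k]=\sqrt{N[k]/\lambda}$ achieves $\dist(\x,\y)\le\varepsilon$ with probability $1-O(1/M)$.
\item[(b)] There are $\varepsilon_0,\lambda_0>0$, independent of $m$, such that for $\lambda\le\lambda_0$ every estimator $\y$ has $\dist(\x,\y)>\varepsilon_0$ with probability tending to one.
\end{itemize}
\end{thm}

\begin{proof}
(a) Let $N$ be Poisson with mean $t$, and put $Q=(\sqrt N-\sqrt t)^2$. Then $Q\le|N-t|$, and $Q\le(N-t)^2/t$ when $t>0$. It follows that $\E Q\le1$ and $\E Q^2\le4$. Conditionally on $\x$, Chebyshev's inequality gives $\|\aaa-|\hat\x|\|^2\le2/\lambda$ with probability at least $1-4/M$. Take $\lambda_1=8/\delta^2$ and apply Theorem \ref{thm:main}.

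(b) For any fixed $\y$ and $g$, we have $\E\|\y-g\x\|^2\ge v_0\alpha^d$. By Lemma \ref{lem:conc} and a union bound over $\mathcal G$, there are $\varepsilon_0,c>0$ such that $\PP(\dist(\x,\y)\le\varepsilon_0)\le e^{-cM}$ for every fixed $\y$ and all large $m$.

With probability tending to one, the total count is at most $J=\lfloor2\lambda_0B^2M\rfloor$. There are $\binom{M+J}{J}$ such count vectors, which is less than $e^{cM/2}$ if $\lambda_0$ is small. After conditioning on the estimator's own randomness, each count vector yields one estimate. A union bound completes the proof.
\end{proof}

\section{Sharpness of the Conditions}
\label{sec:sharp}

In this section, the pixels in $\Lambda$ are i.i.d.\ with a fixed, nonconstant, compactly supported law on $[0,\infty)$. Let $\bar\mu$ be its mean, and let $a_-$ and $a_+$ be the smallest and largest points of its support. Conditions (A1) and (A2) hold for some choice of constants exactly when $a_-=0$ and $a_+\ge2\bar\mu$. Condition (A3) adds that $a_+>2\bar\mu$. Neither requirement can be weakened.

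\begin{thm}
\label{thm:sharp}
In each case below, there are $\varepsilon_0>0$ and an admissible $\y$, depending on $\x$, such that $\res(\x,\y)\to0$ in probability and the stated bound holds with probability tending to one.
\begin{itemize}
\item[(a)] If $a_->0$ or $a_+<2\bar\mu$, then $\Delta(\x,\y)\ge\varepsilon_0$.
\item[(b)] If $a_+\le2\bar\mu$, then $\dist(\x,\y)\ge\varepsilon_0$, with $\y=\x^\circ$.
\end{itemize}
\end{thm}

\begin{proof}
Let $\mathbf S$ be the unit shift along the first axis. For a small fixed $t>0$, put $\U_t=\exp(t(\mathbf S-\mathbf S^{-1}))$. This is an all-pass filter, generated by one of the tangent directions found in \cite{barnett}. The kernel of $\U_t-\mathbf I$ has $\ell_1$-norm at most $e^{2t}-1$.

In case (a), take $\U=\U_t$ if $a_->0$, and $\U=-\U_t$ otherwise. In case (b), take $\U=-\mathbf I$. Let $\y'=\mm+\U\tilde\x$, and let $\y$ agree with $\y'$ on $\Lambda$ and vanish elsewhere.

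In case (b), $\y=\x^\circ\ge0$. In case (a), $\y$ differs on $\Lambda$ from $\x\ge a_-$, or from $\x^\circ\ge2\bar\mu-a_+$, by at most $(e^{2t}-1)a_+$ per pixel. So $\y$ is admissible for small $t$. The kernel of $\U$ has summable tails, uniformly in $m$, and hence $\|\y-\y'\|\to0$.

Since $\U$ multiplies each Fourier coefficient by a unimodular number,
\begin{equation*}
\big|\,|\hat\y'|-|\hat\x|\,\big|\le2\min\big(|\hat\mm|,|\hat{\tilde\x}|\big).
\end{equation*}
The standard bound on the Dirichlet kernel now gives
\begin{equation*}
\E\res(\x,\y')^2\le4a_+\av{|\hat\mm|}=O\big(M^{-1/2}\log^dm\big).
\end{equation*}

It remains to bound the distances. For small $t$, the off-diagonal entries of $\U_t$ are at most $1/2$ in modulus. Its diagonal entries equal the average of $\cos(2t\sin(2\pi k_1/m))$ over $k_1$, which lies in $[0,1-c]$ for some $c=c(t)>0$.

Consequently, the columns of $\U-\varsigma g$ have Euclidean norms bounded below, uniformly in $g\in\mathcal G$. This holds for both signs $\varsigma$ in case (a), and for $\varsigma=1$ in case (b). It follows that $\E\|\y'-g(\mm+\varsigma\tilde\x)\|^2$ is bounded below. Lemma \ref{lem:conc} and a union bound over $\mathcal G$ finish the proof.
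\end{proof}

For example, binary images of density $\rho$ are stably determined, up to $\mathcal G$, exactly when $\rho<1/2$. For pixels that are uniform on $[0,1]$, contrast reversal is a true ambiguity, and it is the only additional one.

{\bf Remark}: If the sign constraint is dropped, the construction with $\U=\U_t$ applies to every nonconstant law. Hence a support constraint alone never gives a size-independent guarantee in this model.

\section{Conclusions}
\label{sec:conclusions}

We have shown that one oversampled Fourier magnitude pattern determines a random nonnegative image at a noise level that is independent of its size, and at a bounded number of photons per pixel. For i.i.d.\ pixels, this happens exactly when the pixel values reach down to zero and up beyond twice their mean. Two effects combine to give the result. Oversampling in two or more dimensions reduces the unknown phases to $o(M)$ parameters, and nonnegativity then removes those that remain.

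An explicit dependence of $\delta$ on $\varepsilon$, and a polynomial-time algorithm that works at a constant noise level, remain open.

\section{Zeros of Gaussian Entire Functions}
\label{sec:zeros}

Irreducibility is the classic source of uniqueness in phase retrieval \cite{bruck,hayes}. Step 1 needs a version of it for a stationary random entire function, which is neither a polynomial nor square integrable, and whose mean is essentially arbitrary. We obtain it by writing down a differential of the third kind on the zero curve, using the Poincar\'e residue \cite{gh}, and applying Stokes' theorem.

Fix $\Omega>0$, and put
\begin{equation*}
\kappa(t)=\int_{-\Omega}^{\Omega}e^{2ut}du,\qquad K(z)=\kappa(\im z_1)\,\kappa(\im z_2).
\end{equation*}
The function $\kappa$ is bounded below, grows exponentially in $|t|$, and changes by a bounded factor over unit distances.

\begin{lem}
\label{lem:zeros}
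Let $\Gamma$ be a centered circular Gaussian entire function on $\C^2$ with
\begin{equation*}
\E\,\Gamma(z)\overline{\Gamma(z')}=\int_{[-\Omega,\Omega]^2}\varphi(u)e^{-iu\cdot(z-\bar z')}du,
\end{equation*}
where $\varphi$ lies between two positive constants. Let $F_0$ be an independent random entire function with $\E|F_0(z)|^2\le CK(z)$. Put $F=F_0+\Gamma$ and $f=F(0,\cdot)$.

Then, almost surely, $Z=\{F=0\}$ is a smooth complex curve, the zeros of $f$ are simple, and all points $(0,s)$ with $f(s)=0$ lie on the same connected component of $Z$.
\end{lem}

\begin{proof}
Bulinskaya's lemma states that a $C^1$ random map from $\mathbb R^p$ to $\mathbb R^q$, with $q>p$ and locally uniformly bounded one-point densities, almost surely has no zero \cite[Prop.~6.11]{aw}. Given $F_0$, the vectors $(F,\partial_1F,\partial_2F)(z)$ and $(f,f')(s)$ are nondegenerate Gaussians, since $1,u_1,u_2$ are linearly independent on the square. So, almost surely, $\nabla F\ne0$ on $Z$ and the zeros of $f$ are simple.

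For integers $Y\ge2$, let $\mathcal B_Y=\{z:|z|<2Y,\ z_1\ne0\}$ and
\begin{equation*}
I_Y=\int_{Z\cap\mathcal B_Y}\frac{1+|f(z_2)|}{|z_1|\,(1+|z_2|)^2\,|\nabla F(z)|}\,dA,
\end{equation*}
where $dA$ is surface area. We first show that
\begin{equation}
\label{eq:IY}
\E I_Y\le C\log^2Y .
\end{equation}

Fix $z$ and $0<r\le1$, and condition on $F_0$. The variance of $\Gamma(z)$ is comparable to $K=K(z)$, so the event $|F(z)|<r$ has probability at most $Cr^2/K$. On this event, $|\Gamma(z)|\le|F_0(z)|+1$.

Let $U$ be one of $\partial_1\Gamma(z)$, $\partial_2\Gamma(z)$ and $\Gamma(0,z_2)$. Its variance is at most $CK$ in the first two cases, and at most $C\kappa(\im z_2)$ in the third. By Gaussian regression on $\Gamma(z)$, the conditional $L^2$-norm of $U$ on the event is at most
\begin{equation*}
C\sqrt{\operatorname{Var}U}\,\big(1+|F_0(z)|/\sqrt K\big).
\end{equation*}
Define
\begin{equation*}
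\Xi=1+\frac{|F_0(z)|+|\nabla F_0(z)|}{\sqrt K}+\frac{|F_0(0,z_2)|}{\sqrt{\kappa(\im z_2)}} .
\end{equation*}
The hypothesis on $F_0$ and Cauchy's estimate give $\E\,\Xi^2\le C$. By the Cauchy--Schwarz inequality,
\begin{align}
\E\Big[\big(1+|f(z_2)|\big)&\,|\nabla F(z)|\,\mathbf 1_{\{|F(z)|<r\}}\Big]\nonumber\\
&\le\frac{Cr^2}{K}\sqrt{\kappa(\im z_2)K}\ \E\,\Xi^2\nonumber\\
&\le\frac{Cr^2}{\sqrt{\kappa(\im z_1)}} .\label{eq:smallball}
\end{align}

The real Jacobian of $F:\C^2\to\C$ is $|\nabla F|^2$. By the coarea formula, every nonnegative lower semicontinuous $H$ satisfies
\begin{equation*}
\int_Z\frac{H\,dA}{|\nabla F|^2}\le\liminf_{r\to0}\frac1{\pi r^2}\int_{\{|F|<r\}}H\,dV .
\end{equation*}
Take $H$ to be $|\nabla F|^2$ times the integrand of $I_Y$ on $\mathcal B_Y$, and zero elsewhere. Fatou's lemma and (\ref{eq:smallball}) give
\begin{equation*}
\E I_Y\le C\!\int_{|z_1|<2Y}\!\frac{dA(z_1)}{|z_1|\sqrt{\kappa(\im z_1)}}\int_{|z_2|<2Y}\!\frac{dA(z_2)}{(1+|z_2|)^2}.
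\end{equation*}
Each integral is $O(\log Y)$, the first because $\kappa^{-1/2}$ decays exponentially. This proves (\ref{eq:IY}). By Fatou's lemma again,
\begin{equation}
\label{eq:liminf}
\liminf_{Y\to\infty}I_Y/Y=0\quad\textrm{almost surely}.
\end{equation}

Now fix a realization with all the above properties. Suppose that $s_0,s_1$ are zeros of $f$, and that the component $Z_0$ of $Z$ through $(0,s_0)$ does not contain $(0,s_1)$. The function
\begin{equation*}
Q(s)=\frac{f(s)}{(s-s_0)(s-s_1)}
\end{equation*}
is entire, and $|Q(s)|\le C'(1+|f(s)|)(1+|s|)^{-2}$ for a constant $C'$ that depends on the realization.

On $Z$, the expressions $dz_1/\partial_2F$ and $-dz_2/\partial_1F$ define the same holomorphic one-form, whose pointwise norm is $1/|\nabla F|$. On $Z_0$, consider the meromorphic form
\begin{equation*}
\omega=\frac{Q(z_2)}{z_1}\,\frac{dz_1}{\partial_2F}.
\end{equation*}
Its only possible poles are the points $(0,s)\in Z_0$, where $f(s)=0$. At such a point, $\partial_2F=f'(s)\ne0$, so $z_1$ is a local coordinate. Also, $Q(s)=0$ unless $s$ is $s_0$ or $s_1$. Hence $\omega$ has exactly one pole on $Z_0$. It is simple, lies at $(0,s_0)$, and has residue $1/(s_0-s_1)$.

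For $Y>|s_0|$, let $\chi$ be a smooth function that equals one on $|z|\le Y$, is supported in $|z|<2Y$, and has $|\nabla\chi|\le C/Y$. Stokes' theorem on $Z_0$ gives
\begin{equation*}
\frac{2\pi}{|s_0-s_1|}=\Big|\int_{Z_0}d\chi\wedge\omega\Big|\le\frac{CC'I_Y}{Y}.
\end{equation*}
This contradicts (\ref{eq:liminf}).
\end{proof}

\begin{lem}
\label{lem:line}
Suppose that an entire function $F$ satisfies the conclusions of Lemma \ref{lem:zeros}, and that $G$ is entire with $GG^\star=FF^\star$. Suppose also that $F(0,\cdot)$ and $G(0,\cdot)$ have exponential type. Then there are real $\theta,\tau$ such that, on the real line, $G(0,s)$ is identically equal to $e^{i(\theta+\tau s)}F(0,s)$ or to $e^{i(\theta+\tau s)}\overline{F(0,s)}$.
\end{lem}

\begin{proof}
If $f=F(0,\cdot)$ has zeros, let $Z_0$ be the component of $Z$ that contains them. This is a connected Riemann surface on which $GG^\star$ vanishes, so $G$ or $G^\star$ vanishes identically on it. Exchanging $G$ and $G^\star$ accounts for the second alternative, so assume that $G$ does.

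The zeros of $f$ are simple, so $\phi=G(0,\cdot)/f$ is entire. This is also true if $f$ has no zeros. Since $\phi\phi^\star=1$, the function $\phi$ has no zeros and is unimodular on the real line. An entire quotient of functions of exponential type has exponential type \cite{boas}. Hadamard's theorem therefore gives $\phi(s)=e^{i(\theta+\tau s)}$ with $\theta,\tau$ real.
\end{proof}

\section{Concentration of Measure}
\label{sec:conc}

The following is a standard consequence of the bounded differences inequality \cite{mcdiarmid}. Distances are measured in the normalized norm $\|\cdot\|$.

\begin{lem}
\label{lem:conc}
Let $\x$ have $M$ independent entries in $[0,B]$. If two Borel sets $\mathcal A,\mathcal A'$ are at distance at least $t$, then
\begin{equation*}
\PP(\mathcal A)\,\PP(\mathcal A')\le\exp(-t^4M/B^4).
\end{equation*}
If $\Phi$ is $1$-Lipschitz, then
\begin{equation*}
\PP\big(|\Phi-\E\Phi|\ge t+4BM^{-1/4}\big)\le4\exp(-t^4M/B^4).
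\end{equation*}
\end{lem}

\begin{proof}
By inner regularity, we may assume that the sets are compact subsets of $[0,B]^M$. Let $H$ be the Hamming distance from $\x$ to $\mathcal A$. It vanishes on $\mathcal A$, and it is at least $s=t^2M/B^2$ on $\mathcal A'$. Changing one entry changes $H$ by at most one, so the bounded differences inequality gives
\begin{equation*}
\PP(\mathcal A)\le e^{-2(\E H)^2/M},\qquad\PP(\mathcal A')\le e^{-2((s-\E H)^+)^2/M}.
\end{equation*}
The product is at most $e^{-s^2/M}$, which is the first claim.

Applying it to level sets of $\Phi$ shows that $\Phi$ differs from its median by at least $t$ with probability at most $4\exp(-t^4M/B^4)$. Integrating this bound shows that the mean and the median differ by at most $4BM^{-1/4}$.
\end{proof}

\end{document}
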